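\documentclass{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propo}{Proposition}[section]
\newtheorem*{conj}{Conjecture}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tp}{\mathsf{T}}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Ad}{Ad}

\title{Free Products and Non-Amenable Subalgebras of von Neumann's Continuous Ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
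Von Neumann's continuous ring $\cM_K$ is the rank completion of the union of
the matrix algebras of size $2^n$ over a field $K$. Elek conjectured that its
countable dimensional rank subalgebras are amenable, as are the von Neumann
subalgebras of the hyperfinite $II_1$-factor. We disprove this conjecture.
Over every field, $\cM_K$ contains two copies of itself that are free in the
sense of rank. It follows that $\cM_K$ contains the free skew field, and also
a closed continuous subfactor that is not isomorphic to $\cM_K$.

\noindent
Our main tool is a construction of matrices that behave almost generically in
all linear systems at once, whatever the size of the system.
\end{abstract}

\section{Introduction}

\subsection{The continuous ring}\label{contring}
We fix a field $K$. Algebras, subalgebras, homomorphisms, tensor products and
free products are taken over $K$, and the first three are unital. A
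\emph{Sylvester rank function} on an algebra assigns a non-negative real
number $\rho(B)$ to each rectangular matrix $B$ over it, subject to the
following rules.
\begin{enumerate}
\item $\rho(0)=0$ and $\rho(1)=1$.
\item $\rho(BC)\leq\min(\rho(B),\rho(C))$.
\item $\rho\begin{pmatrix}B&X\\0&C\end{pmatrix}\geq\rho(B)+\rho(C)$, with
equality if $X=0$.
\end{enumerate}
Such a function is subadditive under sums and under juxtaposition of matrices.
A \emph{rank algebra} is a von Neumann regular algebra with a Sylvester rank
function $\rk$ that vanishes only on zero matrices. A $p\times p$ matrix over
a rank algebra is invertible exactly when its rank is $p$. The completion of a
rank algebra in the metric $\rk(a-b)$ is again a rank algebra \cite{goodearl}.
Skew fields and the matrix algebras $\Mat_m=\Mat_{m\times m}(K)$ have only one
Sylvester rank function. On $\Mat_m$ it is the ordinary rank divided by $m$.

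Let $\cA$ be the direct limit of the algebras $\Mat_{2^n}$ under the block
diagonal embeddings $a\mapsto a\otimes 1$. Its completion $\cM_K$ is
\emph{von Neumann's continuous ring}. Starting from a skew field $D$ in place
of $K$ one obtains a ring $\cM_D$. These rings are \emph{continuous factors}:
they are simple, regular, left and right self-injective, and not Artinian. We
use the following classical facts \cite{goodearl,halperin,ara}.
\begin{itemize}
\item A continuous factor has a unique rank function. The centre of $\cM_K$ is
$K$.
\item If a regular ring has a unique pseudo-rank function, then its completion
is simple, regular, and left and right self-injective.
\item If $d_1\mid d_2\mid\dots$ tends to infinity, then the completion of
$\varinjlim\Mat_{d_n}$ is isomorphic to $\cM_K$ as a rank algebra.
\end{itemize}
The last statement is von Neumann's uniqueness theorem. Ara and Claramunt
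\cite{ara} extended it to all continuous factors that are completions of
ultramatricial algebras; see also \cite{jiang}. Thus $\cM_K$ is the
counterpart, for ranks, of the hyperfinite $II_1$-factor.

\subsection{Elek's conjecture}
An algebra $A$ is \emph{amenable} if for all $a_1,\dots,a_r\in A$ and
$\epsilon>0$ there is a non-zero finite dimensional subspace $W\subseteq A$
with $\dim(W+a_iW)\leq(1+\epsilon)\dim W$ for every $i$. In \cite{elekconnes}
Elek embedded the group algebra of a finitely generated amenable group
$\Gamma$ in the completion of an ultramatricial algebra. For $K=\C$ this
completion contains the regular closure $R(\Gamma)$ of $\C\Gamma$ in the
algebra of affiliated operators. His idea was to tile each F\o lner set by
F\o lner sets of the previous generation. The truncated convolution operators
of two consecutive generations then differ by a matrix of small rank, so they
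form a Cauchy sequence.

Later he realized the limits of hyperfinite sequences of modules in $\cM_K$,
and proposed that amenability characterizes the subalgebras of this ring.

\begin{conj}[{\cite[Conjecture 3]{elekinf}}]
Let $K$ be a finite field.
\begin{enumerate}
\item[(a)] Every amenable rank algebra of countable dimension embeds in
$\cM_K$.
\item[(b)] Every rank subalgebra of $\cM_K$ of countable dimension is
amenable.
\end{enumerate}
\end{conj}

Part (b) is the analogue of Connes' theorem that every von Neumann subalgebra
of the hyperfinite $II_1$-factor is hyperfinite \cite{connes}. Linear tilings
have since been developed for amenable domains by Bachner \cite{bachner}, and
Thom and Wang \cite{thomwang} embedded the skew field of the complex Weyl
algebra in the affiliated operators of every $II_1$-algebra. Free subgroups of
the unit group of $\cM_K$ were found by Carderi and Thom \cite{carderi}. Free
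subgroups and free subalgebras do not contradict (b), since an amenable skew
field can contain them \cite{makar}. The natural test case is the \emph{free
skew field} $\cF_r$, the universal skew field of fractions of
$K\langle x_1,\dots,x_r\rangle$. For $r\geq2$ it is not amenable and lies in
no amenable skew field; see \cite{elekskew} and \cite[Section 7]{elekinf}.

\subsection{Free products}
Subalgebras of $\cM_K$ can be placed so that every matrix over their free
product has the largest rank it could possibly have. This is our main result.

\begin{theorem}\label{main}
For every field $K$ there are rank preserving embeddings
$\iota_1,\iota_2:\cM_K\to\cM_K$ with the following property. Let $A_1,A_2$ be
subalgebras of $\cM_K$ and let $\iota:A_1*A_2\to\cM_K$ be the homomorphism
induced by $\iota_1$ and $\iota_2$. Then $\rk\circ\,\iota$ is the largest
Sylvester rank function on $A_1*A_2$ that agrees with $\rk$ on the matrices
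over $A_1$ and on the matrices over $A_2$.
\end{theorem}

\begin{theorem}\label{skew}
Let $K$ be any field.
\begin{enumerate}
\item The free skew field $\cF_r$ embeds in $\cM_K$ for every $r\geq1$.
\item If two skew fields $D_1,D_2$ embed in $\cM_K$, then so does the
universal skew field of fractions of $D_1*D_2$.
\end{enumerate}
\end{theorem}

If $K$ is finite, then $\cF_2$ is countable. Hence \emph{part (b) of the
conjecture is false for every finite field}. We do not decide part (a). By a
theorem of Linnell \cite{linnell}, the regular closure $R(F_r)$ of the free
group $F_r$ is the free skew field over $\C$. So $R(F_r)$ embeds in $\cM_\C$,
and the von Neumann rank of the matrices over $\C F_r$ is induced from
$\cM_\C$, although $F_r$ is not amenable for $r\geq 2$. We do not claim that
this embedding respects the involutions.

\subsection{Subfactors}
One might try to rescue (b) by replacing amenability with approximation by
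matrix algebras in the rank metric. The next theorem shows that the analogue
of Connes' theorem fails in this form too.

\begin{theorem}\label{subfactor}
For every field $K$, the ring $\cM_K$ has a closed subalgebra $\cN$ which is a
continuous factor with centre $K$ and contains two elements $x,y$ such that
\begin{equation}\label{gap}
\rk(e)(1-\rk(e))\leq\rk(xe-ex)+\rk(ye-ey)
\end{equation}
for every idempotent $e\in\cN$. The ring $\cN$ is not isomorphic to $\cM_K$,
nor to $\cM_D$ for any skew field $D$.
\end{theorem}

The proof of Theorem \ref{main} builds Cauchy sequences, as does \cite{elekconnes}. Each
generation is a direct sum of copies of the previous one, corrected by a
matrix of small rank. Our tiles are pairs of matrix algebras in almost free
position, and the correction is chosen in general position. Such a correction
has small rank on the whole space, but its restriction to each single tile may
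have large rank. This is why no F\o lner subspaces arise.

Several other ideas have precedents. Maximal ranks on free products of simple
Artinian rings were studied by Schofield \cite{schofield}, and a maximality
property of free random variables is proved in \cite{acsy}. For one fixed
linear system, Proposition \ref{generic} is a form of the description of
generic ranks by shrunk subspaces \cite{crawley,fortin}. We need it uniformly
over all systems and give a complete proof; see \cite{bjp} for related
approximation results. Our proof uses concavity of generic ranks, as in
\cite{derksen}, and an averaging step modelled on the pinning argument of
\cite{coja}. The derivation in Section \ref{last} plays the same role as in
Dabrowski's proof of the absence of property $\Gamma$ \cite{dabrowski}.

\section{Rank functions on free products}
Let $B_1,B_2$ be $p\times r$ matrices over $\cM_K$. Define
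\begin{equation}\label{nu}
\nu(B_1,B_2)=\inf\big(\rk(C+DB_1)+\rk(C-DB_2)+p-c\big).
\end{equation}
The infimum is taken over $0\leq c\leq r+p$ and over all matrices $(C\ D)$
over $K$ with $c$ linearly independent rows, where $C$ has $r$ columns and $D$
has $p$ columns. Replacing $B_j$ by $B_j'$ changes $\nu$ by at most
$\rk(B_j-B_j')$, so $\nu$ is continuous.

\begin{lemma}\label{upper}
Let $A_1,A_2$ be subalgebras of $\cM_K$.
\begin{enumerate}
\item For every matrix $B$ over $A_1*A_2$ there are an integer $h\geq0$ and
matrices $B_j$ over $A_j$ such that $\rho(B)=\rho(B_1+B_2)-h$ for every
Sylvester rank function $\rho$ on $A_1*A_2$.
\item If $\rho$ agrees with $\rk$ over $A_1$ and over $A_2$, then
$\rho(B_1+B_2)\leq\nu(B_1,B_2)$ for all $p\times r$ matrices $B_j$ over $A_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Elementary operations turn
$\left(\begin{smallmatrix}z+ab&0\\0&1\end{smallmatrix}\right)$ into
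$\left(\begin{smallmatrix}z&a\\-b&1\end{smallmatrix}\right)$. By repeating
this step we shorten all products until every entry lies in $A_1+A_2$. This
proves the first part.

For the second, let
$M=\left(\begin{smallmatrix}1_r&-1_r\\B_1&B_2\end{smallmatrix}\right)$, so
that $\rho(M)=r+\rho(B_1+B_2)$. Complete $(C\ D)$ to an invertible matrix over
$K$ and multiply $M$ by it on the left. The first $c$ rows of the product form
the matrix $(C+DB_1\ \ {-C}+DB_2)$, and there are $r+p-c$ further rows. Hence
$\rho(M)\leq\rk(C+DB_1)+\rk(C-DB_2)+r+p-c$.
\end{proof}

Let $f:A\to\cR$ be a homomorphism to a rank algebra. Its \emph{rational
closure} $\Rat(f)$ consists of the elements
\begin{equation}\label{expr}
f(u)f(B)^{-1}f(v),
\end{equation}
where $u$ is a row, $v$ is a column and $B$ is a square matrix over $A$ with
$f(B)$ invertible. It is a subalgebra containing $f(A)$, and it contains the
inverse of each of its elements that is a unit of $\cR$
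\cite[Chapter 7]{cohnfir}.

\begin{lemma}\label{rational}
The rank of an element of $\Rat(f)$ differs by an integer from the rank of
$f(B')$ for some matrix $B'$ over $A$. If $f':A\to\cR'$ induces the same
Sylvester rank function on $A$ as $f$, then
$f(u)f(B)^{-1}f(v)\mapsto f'(u)f'(B)^{-1}f'(v)$ is a well-defined homomorphism
on $\Rat(f)$.
\end{lemma}

\begin{proof}
If $B$ has size $p$, then the rank of \eqref{expr} is
$\rk f\left(\begin{smallmatrix}B&v\\u&0\end{smallmatrix}\right)-p$. So the
induced rank function decides whether $f(B)$ is invertible and whether
\eqref{expr} is zero. Sums, differences and products of expressions
\eqref{expr} are expressions of the same kind, given by block matrix formulas
that do not depend on $f$. The second statement follows.
\end{proof}

\section{Almost free pairs and generic maps}\label{pairs}
In Sections \ref{pairs}--\ref{steps} all vector spaces are finite dimensional.
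For $V\neq0$ and a subspace $X\subseteq E\otimes V$ we write
$$|X|=\frac{\dim X}{\dim V}.$$
Likewise, $\rk$ on $\End(V)$ is the ordinary rank divided by $\dim V$. An
operator on $V$ acts on $E\otimes V$ through the second factor.

Let $\alpha:\Mat_m\to\End(V)$ be a representation. Then
$V\cong K^m\otimes H$ as a module. For a subspace $N\subseteq E\otimes K^m$
put
$$\alpha[N]=N\otimes H\subseteq E\otimes V.$$
This does not depend on the chosen isomorphism. The operation
$N\mapsto\alpha[N]$ preserves intersections and $|\cdot|$, and it commutes
with passing to subspaces and quotients of $E$. For $\Lambda\subseteq E$ we
have $\alpha[\Lambda\otimes K^m]=\Lambda\otimes V$, and we write
$N(\Lambda)=N\cap(\Lambda\otimes K^m)$. If $v\in\End(V)$ is invertible, then
$(\Ad v\circ\alpha)[N]=v\,\alpha[N]$, where $\Ad v(a)=vav^{-1}$.

Now let $\alpha_j:\Mat_{m_j}\to\End(V)$, $j=1,2$, be two representations on
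the same space. For $N_j\subseteq E\otimes K^{m_j}$ define
$$\mu(N_1,N_2)=\max_{\Lambda\subseteq E}
\big(|N_1(\Lambda)|+|N_2(\Lambda)|-\dim\Lambda\big).$$
Counting dimensions inside $\Lambda\otimes V$ shows that
$|\alpha_1[N_1]\cap\alpha_2[N_2]|\geq\mu(N_1,N_2)$. We call the pair
$(\alpha_1,\alpha_2)$ \emph{$\delta$-free} if
\begin{equation}\label{free}
|\alpha_1[N_1]\cap\alpha_2[N_2]|\leq\mu(N_1,N_2)+\delta\dim E
\end{equation}
for \emph{all} $E$, $N_1$ and $N_2$. If $(\alpha_1,\alpha_2)$ is
$\delta$-free, then so is its amplification
$(\alpha_1\otimes1,\alpha_2\otimes1)$ on $V\otimes K^l$.

We shall construct such pairs from the following proposition. Fix non-zero
spaces $P$ and $Q$. A \emph{system} $\theta$ consists of spaces $W,E$ and
linear maps
$$\theta_P:W\to E\otimes P,\qquad\theta_Q:W\to E\otimes Q.$$
For $\Lambda\subseteq E$ let $W(\Lambda)$ be the space of those $w\in W$ for
which $\theta_Pw\in\Lambda\otimes P$ and $\theta_Qw\in\Lambda\otimes Q$. Put
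$$\mu(\theta)=\max_{\Lambda\subseteq E}
\big(\dim W(\Lambda)-\dim Q\cdot\dim\Lambda\big).$$
A linear map $U:P\otimes K^l\to Q\otimes K^l$ gives rise to the map
$$\theta[U]=\theta_Q\otimes1_l-(1_E\otimes U)(\theta_P\otimes1_l):
W\otimes K^l\to E\otimes Q\otimes K^l.$$
It sends $W(\Lambda)\otimes K^l$ into $\Lambda\otimes Q\otimes K^l$, so its
kernel has dimension at least $l\mu(\theta)$. A single $U$ can come close to
this bound for all systems.

\begin{propo}\label{generic}
For all non-zero $P,Q$ and all $\eta>0$ there are $l\geq1$ and a linear map
$U:P\otimes K^l\to Q\otimes K^l$ such that every system $\theta$ satisfies
\begin{equation}\label{genineq}
\dim\ker\theta[U]\leq l\big(\mu(\theta)+\eta\dim E\big).
\end{equation}
If $P=Q$, then $U$ can be chosen invertible.
\end{propo}

\section{Proof of Proposition \ref{generic}}
We first treat a matrix $U$ of indeterminates, and then replace it by a direct
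sum of specializations. Fix a system $\theta$ and write $s=\dim E$, $q=\dim Q$
and $\mu=\mu(\theta)$. Let $\{e_b\}$ be a basis of $P\oplus Q$ made of a basis
of $P$ and a basis of $Q$. Define $\theta_b:W\to E$ by
$(\theta_Pw,\theta_Qw)=\sum_b\theta_b(w)\otimes e_b$. Let $F$ be the field of
rational functions over $K$ in the indeterminates $t_{i,c,b}$, where
$i,c\geq1$. A subscript $F$ denotes extension of scalars.

\begin{lemma}\label{descent}
Every $F$-subspace $\Lambda\subseteq E_F$ satisfies
$\dim_FW_F(\Lambda)\leq\mu+q\dim_F\Lambda$.
\end{lemma}

\begin{proof}
Let $f(\Lambda)=\dim_FW_F(\Lambda)-q\dim_F\Lambda$. We have
$W_F(\Lambda\cap\Lambda')=W_F(\Lambda)\cap W_F(\Lambda')$ and
$W_F(\Lambda+\Lambda')\supseteq W_F(\Lambda)+W_F(\Lambda')$. Therefore
$$f(\Lambda+\Lambda')+f(\Lambda\cap\Lambda')\geq f(\Lambda)+f(\Lambda').$$
So a sum of two maximizers of $f$ is a maximizer, and there is a unique
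largest one. It is invariant under all permutations of the indeterminates.
The entries of its reduced echelon basis are then fixed by these permutations.
As there are infinitely many indeterminates, these entries lie in $K$. Hence
$\max f=\mu$.
\end{proof}

For $w=(w_1,\dots,w_k)\in W_F^k$ let
$$\phi_i(w)=\sum_{c=1}^k\sum_bt_{i,c,b}\,\theta_b(w_c)\in E_F.$$
For $k,j\geq0$ we set
\begin{align*}
Z(k,j)&=\{w\in W_F^k\mid\phi_1(w)=\dots=\phi_j(w)=0\},\\
g(k,j)&=\dim_FZ(k,j),\\
a(k,j)&=g(k,j)-g(k,j+1)=\dim_F\phi_{j+1}(Z(k,j)).
\end{align*}
Clearly $g(0,j)=0$ and $0\leq a(k,j)\leq s$. The numbers $a(k,j)$ are
non-increasing in $j$. Indeed,
$\phi_{j+2}(Z(k,j+1))\subseteq\phi_{j+2}(Z(k,j))$, and exchanging the
indeterminates of $\phi_{j+1}$ with those of $\phi_{j+2}$ shows that the
larger space has dimension $a(k,j)$.

\begin{lemma}\label{cavity}
For $k\geq1$ and $j\geq0$,
$$g(k,j+1)-g(k-1,j+1)\leq\mu+q\,a(k,j).$$
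\end{lemma}

\begin{proof}
Let $\Lambda=\phi_{j+1}(Z(k,j))$ and let $w\in Z(k,j+1)$. Fix $b$, and let
$\partial$ be differentiation with respect to $t_{j+1,k,b}$, acting
coordinatewise. This indeterminate does not occur in $\phi_1,\dots,\phi_j$, so
$\partial w\in Z(k,j)$. Differentiating $\phi_{j+1}(w)=0$ gives
$$\theta_b(w_k)=-\phi_{j+1}(\partial w)\in\Lambda.$$
This holds for all $b$, so $w_k\in W_F(\Lambda)$. The map $w\mapsto w_k$ on
$Z(k,j+1)$ has kernel $Z(k-1,j+1)\oplus0$. Since $\dim_F\Lambda=a(k,j)$, the
claim follows from Lemma \ref{descent}.
\end{proof}

\begin{lemma}\label{indet}
Let $T\geq1$ be an integer and $\kappa=T^2$. Let $\mathbf U$ be a
$q\kappa\times(\dim P)\kappa$ matrix of independent indeterminates. Then
$$\dim\ker\theta[\mathbf U]\leq\kappa\Big(\mu+\frac{(q^2+1)s}{T}\Big).$$
\end{lemma}

\begin{proof}
Let $k,t\geq1$ and $j=q(k-1)+t$. By Lemma \ref{cavity} and the monotonicity of
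$a$,
\begin{align*}
g(k,j+q)-g(k-1,j)&=g(k,j)-g(k-1,j)-\sum_{i=0}^{q-1}a(k,j+i)\\
&\leq\mu+q\big(a(k,j-1)-a(k,j+q-1)\big).
\end{align*}
Summing over $k=1,\dots,\kappa$ we obtain
$$g(\kappa,q\kappa+t)\leq\kappa\mu+q\sum_{k=1}^{\kappa}
\big(a(k,q(k-1)+t-1)-a(k,qk+t-1)\big).$$
For fixed $k$, the sum of the last bracket over $t=1,\dots,T$ telescopes and
is at most $qs$. So $g(\kappa,q\kappa+t)\leq\kappa\mu+\kappa q^2s/T$ for some
$t\leq T$. Dropping the last $t$ equations raises the dimension by at most
$Ts=\kappa s/T$. Hence
$$g(\kappa,q\kappa)\leq\kappa\big(\mu+(q^2+1)s/T\big).$$

Consider the coefficient matrix $(t_{i,c,b})$ of
$\phi_1,\dots,\phi_{q\kappa}$, where $c\leq\kappa$. Its columns with
$e_b\in Q$ form an invertible square matrix. Multiplying the equations by the
inverse, we see that $Z(\kappa,q\kappa)=\ker\theta[U_0]$ for some matrix $U_0$
over $F$. The rank of $\theta[\mathbf U]$ is at least that of its
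specialization $\theta[U_0]$, and the lemma follows.
\end{proof}

\begin{lemma}\label{grid}
Let $L$ be a field and $I\subseteq L$ a non-empty finite set. Let $M(z)$ be a
matrix with $p$ rows whose entries are affine functions of
$z=(z_1,\dots,z_n)$ over $L$. Then the average of $\rank M(\zeta)$ over
$\zeta\in I^n$ is at least $\rank_{L(z)}M(z)-np/|I|$.
\end{lemma}

\begin{proof}
Suppose that $n=1$, and let $r\leq p$ be the rank over $L(z)$. A non-zero
$r\times r$ minor has degree at most $r$. It vanishes at $\zeta$ to order at
least $r-\rank M(\zeta)$. Thus
$\sum_{\zeta\in I}(r-\rank M(\zeta))\leq p$. In general we specialize the
variables one at a time, adjoining the remaining ones to the ground field.
\end{proof}

Now choose $T$ with $(q^2+1)/T\leq\eta/2$, and let $\kappa=T^2$. Let $n$ be
the number of entries of $\mathbf U$. Choose a finite extension $L$ of $K$ and
a finite set $I\subseteq L$ with $nq/|I|\leq\eta/2$. None of these choices
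depends on $\theta$. Let $U$ be the direct sum of the $|I|^n$ specializations
$\mathbf U(\zeta)$, $\zeta\in I^n$, regarded as a $K$-linear map
$$P\otimes K^\kappa\otimes L^{I^n}\to Q\otimes K^\kappa\otimes L^{I^n}.$$
Here $l=\kappa[L:K]|I|^n$. The matrix $\theta[\mathbf U]$ has $sq\kappa$ rows.
By Lemmas \ref{indet} and \ref{grid},
$$\dim_K\ker\theta[U]=[L:K]\sum_\zeta\dim_L\ker\theta[\mathbf U(\zeta)]
\leq l\Big(\mu+\frac{(q^2+1)s}{T}+\frac{nqs}{|I|}\Big).$$
This proves \eqref{genineq}.

Finally, let $P=Q$. The system with $E=K$, $W=P$, $\theta_P=\mathrm{id}$ and
$\theta_Q=0$ has $\mu(\theta)=0$, so $\dim\ker U\leq l\eta$. We can therefore
make $U$ invertible by adding a matrix of rank at most $l\eta$. This changes
the left side of \eqref{genineq} by at most $l\eta\dim E$. Starting with
$\eta/2$ in place of $\eta$, we get the last statement. \qed

\section{Refining and correcting almost free pairs}\label{steps}
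We need two operations on pairs. The first enlarges one of the matrix algebras
at an arbitrarily small loss of freeness. We regard $\Mat_m$ as the subalgebra
$\Mat_m\otimes1$ of $\Mat_m\otimes\Mat_2=\Mat_{2m}$.

\begin{propo}\label{refine}
Let $(\alpha_1,\alpha_2)$ be a $\delta$-free pair on $V$ and let $\eta>0$.
On some amplification of $V$, the representation $\alpha_1\otimes1$ extends to
a representation $\alpha_1'$ of $\Mat_{2m_1}$ such that
$(\alpha_1',\alpha_2\otimes1)$ is $(\delta+\eta)$-free. The same holds with
the indices exchanged.
\end{propo}

\begin{proof}
Write $m=m_1$ and $V=K^m\otimes H$ as an $\alpha_1$-module. Put
$H'=H\otimes K^2$ and $V'=V\otimes K^2=K^m\otimes H'$. Let $\beta$ be the
action of $\Mat_m\otimes\Mat_2$ on the factors $K^m$ and $K^2$ of $V'$.
Proposition \ref{generic} with $P=Q=H'$ gives an invertible operator $U$ on
$H'\otimes K^l$. Define
$$\alpha_1'=\Ad(1_{K^m}\otimes U)\circ(\beta\otimes1_l).$$
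Since $1_{K^m}\otimes U$ commutes with $\Mat_m$, this extends
$\alpha_1\otimes1$.

Let $N_1\subseteq E\otimes K^{2m}$ and $N_2\subseteq E\otimes K^{m_2}$, and
put $s=\dim E$. The spaces $X_1=\beta[N_1]$ and
$X_2=(\alpha_2\otimes1_2)[N_2]$ lie in $E\otimes V'=E'\otimes H'$, where
$E'=E\otimes K^m$. Consider the system over $E'$ with $W=X_1\oplus X_2$, in
which $\theta_P$ and $\theta_Q$ are the projections to $X_1$ and $X_2$. The
kernel of $\theta[U]$ is isomorphic to
$Y=\alpha_1'[N_1]\cap(\alpha_2\otimes1)[N_2]$. Divide \eqref{genineq} by
$l\dim V'$. We find a subspace $G\subseteq E'$ such that
$\hat G=G\otimes H'$ satisfies
$$|Y|\leq|X_1\cap\hat G|+|X_2\cap\hat G|-|\hat G|+\eta s,$$
where the dimensions on the right are normalized by $\dim V'$.

Note that $\hat G=(\alpha_1\otimes1_2)[G]$. By $\delta$-freeness there is
$\Lambda\subseteq E$ such that, with $\hat\Lambda=\Lambda\otimes V'$,
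$$|X_2\cap\hat G|\leq|\hat G\cap\hat\Lambda|+|N_2(\Lambda)|-\dim\Lambda
+\delta s.$$
Both $X_1\cap\hat G$ and $\hat G\cap\hat\Lambda$ lie in $\hat G$, so
$$|X_1\cap\hat G|+|\hat G\cap\hat\Lambda|-|\hat G|
\leq|X_1\cap\hat\Lambda|=|N_1(\Lambda)|.$$
Together these inequalities give $|Y|\leq\mu(N_1,N_2)+(\delta+\eta)s$.
\end{proof}

The second operation is the heart of the construction. A defect $\delta$ can
be removed almost completely by a correction of rank about $\delta$.

\begin{propo}\label{correct}
Let $(\alpha_1,\alpha_2)$ be a $\delta$-free pair on $V$, where $\delta\dim V$
is a positive integer, and let $\eta>0$. On some amplification of $V$ there is
an invertible operator $v$ with $\rk(v-1)\leq\delta+\eta$ such that the pair
$(\alpha_1\otimes1,\ \Ad v\circ(\alpha_2\otimes1))$ is $\eta$-free.
\end{propo}

\begin{proof}
Put $d=\dim V$, $q=\delta d$ and $\epsilon=\eta/4$. We apply Proposition
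\ref{generic} twice, with error $\epsilon$. For the spaces $V$ and $K^q$ it
gives a map
$$U_1:V'\to P',\qquad\text{where } V'=V\otimes K^l,\quad P'=K^q\otimes K^l.$$
For the spaces $P'$ and $V'$ it gives a map
$U_2:P'\otimes K^{l'}\to V'\otimes K^{l'}$. Define the operator
$$w=1+U_2(U_1\otimes1_{l'})$$
on $V\otimes K^{ll'}$. It satisfies $\rk(w-1)\leq q/d=\delta$.

Let $N_j\subseteq E\otimes K^{m_j}$, $X_j=\alpha_j[N_j]$ and $s=\dim E$. Put
$$\Delta=\{(x_1,x_2)\in(X_1\oplus X_2)\otimes K^{ll'}\mid x_1=wx_2\}.$$
We claim that
\begin{equation}\label{claim}
\frac{\dim\Delta}{dll'}\leq\mu(N_1,N_2)+2\epsilon s.
\end{equation}

First we use $U_2$. The space $\Delta$ is the kernel of $\theta[U_2]$ for the
system on $(X_1\oplus X_2)\otimes K^l$ given by
$\theta_P(x_1,x_2)=U_1x_2$ and $\theta_Q(x_1,x_2)=x_1-x_2$. So there is a
subspace $S\subseteq E$ with
\begin{equation}\label{one}
\dim\Delta\leq l'\big(\dim\Delta_S-dl\dim S+\epsilon s\big),
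\end{equation}
where $\Delta_S$ is the set of those
$(x_1,x_2)\in(X_1\oplus X_2)\otimes K^l$ for which $x_1-x_2\in S\otimes V'$
and $U_1x_2\in S\otimes P'$.

Next we use $U_1$. Let
$$W_S=\{(x_1,x_2)\in X_1\oplus X_2\mid x_1-x_2\in S\otimes V\}.$$
Consider the system on $W_S$ over $E/S$ in which $\theta_P(x_1,x_2)$ is the
image of $x_2$ in $(E/S)\otimes V$ and $\theta_Q=0$. For this system the
kernel of $\theta[U_1]$ is $\Delta_S$. So there is a subspace $T$ with
$S\subseteq T\subseteq E$ and
\begin{equation}\label{two}
\dim\Delta_S\leq l\big(\dim W_{S,T}-q\dim(T/S)+\epsilon s\big),
\end{equation}
where $W_{S,T}$ consists of the pairs in $W_S$ with $x_1,x_2\in T\otimes V$.

Finally we use the freeness of $(\alpha_1,\alpha_2)$ on the subquotient $T/S$.
Let $\bar N_j$ be the image of $N_j(T)$ in $(T/S)\otimes K^{m_j}$. Reducing
$x_2$ modulo $S\otimes V$ maps $W_{S,T}$ onto
$\alpha_1[\bar N_1]\cap\alpha_2[\bar N_2]$, with kernel
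$\alpha_1[N_1(S)]\oplus\alpha_2[N_2(S)]$. For $S\subseteq\Lambda\subseteq T$
we have $|\bar N_j(\Lambda/S)|=|N_j(\Lambda)|-|N_j(S)|$. Therefore
\eqref{free} gives, for some such $\Lambda$,
\begin{align}
\frac{\dim W_{S,T}}{d}
&\leq|N_1(\Lambda)|+|N_2(\Lambda)|-\dim(\Lambda/S)+\delta\dim(T/S)\notag\\
&\leq\mu(N_1,N_2)+\dim S+\delta\dim(T/S).\label{three}
\end{align}
Substitute \eqref{three} into \eqref{two}, and the result into \eqref{one}.
The terms with $\dim(T/S)$ cancel because $q=\delta d$, and so do the terms
with $\dim S$. This proves \eqref{claim}.

Take $E=K$, $N_1=0$ and $N_2=K^{m_2}$. Then $\mu(N_1,N_2)=0$ and
$\Delta\cong\ker w$. So by \eqref{claim} there is an invertible $v$ with
$\rk(v-w)\leq2\epsilon$. For arbitrary $E,N_1,N_2$, replacing $w$ by $v$
raises the left side of \eqref{claim} by at most $2\epsilon s$. After this
replacement $\Delta$ is isomorphic to the intersection of
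$X_1\otimes K^{ll'}$ and $v(X_2\otimes K^{ll'})$. Hence the new pair is
$4\epsilon$-free, and $\rk(v-1)\leq\delta+2\epsilon$.
\end{proof}

\section{Embedding free products in the continuous ring}

\subsection{The proof of Theorem \ref{main}}
We construct spaces $V_n$, each an amplification of the previous one, and
$2^{-n}$-free pairs $(\alpha_1^n,\alpha_2^n)$ of representations of
$\Mat_{2^n}$ on $V_n$. We start with $V_0=K$; every pair is $1$-free.

Given the $n$-th pair, apply Proposition \ref{refine} to both representations
in turn, with $\eta=2^{-n-1}$. We get a $2^{1-n}$-free pair of representations
of $\Mat_{2^{n+1}}$ that extend amplifications of $\alpha_1^n$ and
$\alpha_2^n$. The dimension of their space is divisible by $2^{n+1}$, so
Proposition \ref{correct} applies with $\delta=2^{1-n}$ and $\eta=2^{-n-1}$.
It yields the next pair, using an operator $v$ with $\rk(v-1)\leq2^{2-n}$.
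Since $\rk(vav^{-1}-a)\leq2\rk(v-1)$, we have
\begin{equation}\label{cauchy}
\rk\big(\alpha_j^{n+1}(a)-\alpha_j^n(a)\otimes1\big)\leq2^{3-n}
\qquad(a\in\Mat_{2^n},\ j=1,2).
\end{equation}

By von Neumann's uniqueness theorem we may identify the completion of
$\varinjlim\End(V_n)$ with $\cM_K$. By \eqref{cauchy} the limit
$$\iota_j(a)=\lim_{n\to\infty}\alpha_j^n(a)$$
exists for every $a\in\cA$. Each $\iota_j:\cA\to\cM_K$ is a homomorphism. It
preserves the ranks of matrices, since $\Mat_{2^n}$ has only one Sylvester
rank function. So it extends to a rank preserving embedding of $\cM_K$.

\begin{lemma}\label{formula}
For all $p\times r$ matrices $B_1,B_2$ over $\cM_K$,
$$\rk\big(\iota_1(B_1)+\iota_2(B_2)\big)=\nu(B_1,B_2).$$
\end{lemma}

\begin{proof}
The inequality $\leq$ is Lemma \ref{upper}. Both sides are continuous, so for
the converse we may assume that $B_1,B_2$ are matrices over $\cA$. Let $n$ be
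so large that their entries lie in $\Mat_{2^n}$. Put $E=K^r\oplus K^p$, and
let $N_1,N_2\subseteq E\otimes K^{2^n}$ be the graphs of $B_1$ and $-B_2$.
Then
$$|\alpha_1^n[N_1]\cap\alpha_2^n[N_2]|
=r-\rk\big(\alpha_1^n(B_1)+\alpha_2^n(B_2)\big).$$
Every $\Lambda\subseteq E$ is the kernel of a matrix $(C\ D)$ as in
\eqref{nu}. For it we have $\dim\Lambda=r+p-c$ and
$$|N_1(\Lambda)|=r-\rk(C+DB_1),\qquad|N_2(\Lambda)|=r-\rk(C-DB_2).$$
Hence $\mu(N_1,N_2)=r-\nu(B_1,B_2)$. Now \eqref{free} reads
$$\rk\big(\alpha_1^n(B_1)+\alpha_2^n(B_2)\big)\geq\nu(B_1,B_2)-2^{-n}(r+p),$$
and we let $n\to\infty$.
\end{proof}

Let $A_1,A_2$ be subalgebras of $\cM_K$. The function $\rk\circ\,\iota$ agrees
with $\rk$ over both of them. Let $\rho$ be any Sylvester rank function on
$A_1*A_2$ with this property. Given a matrix $B$, choose $h,B_1,B_2$ as in
Lemma \ref{upper}. By Lemmas \ref{upper} and \ref{formula},
\begin{equation}\label{maximal}
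\rho(B)\leq\nu(B_1,B_2)-h=\rk\iota(B).
\end{equation}
This proves Theorem \ref{main}. \qed

\subsection{The proof of Theorem \ref{skew}}\label{skewproof}
A $p\times p$ matrix over a ring is \emph{full} if it is not the product of a
$p\times(p-1)$ matrix and a $(p-1)\times p$ matrix. We use two theorems of
Cohn \cite{cohnskew,cohnfir}. Free algebras, and free products of skew fields
over $K$, are free ideal rings. The ring obtained from a free ideal ring by
universally inverting all full matrices is a skew field, namely its universal
skew field of fractions.

Let $D_1,D_2\subseteq\cM_K$ be skew fields, and let $D$ be the universal skew
field of fractions of $D_1*D_2$. The rank over $D$ is a Sylvester rank
function on $D_1*D_2$. It agrees with $\rk$ over $D_1$ and $D_2$, because a
skew field has only one such function. By Theorem \ref{main}, a full
$p\times p$ matrix $B$ satisfies $\rk\iota(B)\geq p$, so $\iota(B)$ is
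invertible. Thus $\iota$ extends to a homomorphism $D\to\cM_K$, which is
injective since $D$ is a skew field. This proves the second part.

For the first part, let $J_n\in\Mat_{2^n}$ be the nilpotent Jordan block. The
matrices $J_n\oplus J_n$ and $J_{n+1}$ differ in one entry, so
$$\tau=\lim_{n\to\infty}J_n\in\cM_K$$
exists. (This is the tiling construction for $\Gamma=\Z$.) If $f$ is a
non-zero polynomial, then the kernel of $f(J_n)$ has dimension at most
$\deg f$. Hence $f(\tau)$ is invertible, and $\cF_1=K(\tau)\subseteq\cM_K$.

Suppose that $\cF_{r-1}$ embeds in $\cM_K$. A full matrix over
$K\langle x_1,\dots,x_{r-1}\rangle$ stays full over
$K\langle x_1,\dots,x_r\rangle$, as one sees by setting $x_r=0$. So we have
homomorphisms
$$K\langle x_1,\dots,x_r\rangle\to\cF_{r-1}*K(x_r)\to\cF_r.$$
Apply Theorem \ref{main} to $A_1=\cF_{r-1}$, $A_2=K(\tau)\cong K(x_r)$ and the
rank function induced from $\cF_r$. It shows that every full matrix over the
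free algebra becomes invertible over $\cM_K$. Therefore $\cF_r$ embeds in
$\cM_K$. \qed

\section{The proof of Theorem \ref{subfactor}}\label{last}

\subsection{The strategy of the proof}
Let $\iota:\cA*\cA\to\cM_K$ be induced by $\iota_1$ and $\iota_2$. We put
$$\cN_\infty=\Rat(\iota),\qquad\cN=\overline{\cN_\infty},\qquad
x=\iota_1(\tau),\qquad y=\iota_2(\tau).$$
Note that $x,y\in\cN$. We first check that $\cN$ is a continuous factor. Then
we use Theorem \ref{main} to construct a derivation of $\cN_\infty$ that
vanishes on $\iota_1(\cA)$ and is inner on $\iota_2(\cA)$. Evaluating it on
commutators gives \eqref{gap}.

\subsection{The subfactor}
Let $\cN_n$ be the rational closure of the restriction of $\iota$ to
$\Mat_{2^n}*\Mat_{2^n}$. Then $\cN_\infty$ is the increasing union of the
$\cN_n$.

\begin{lemma}
Each $\cN_n$ is simple Artinian, and $\cN$ is a continuous factor.
\end{lemma}

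\begin{proof}
If $B_1,B_2$ are matrices over $\Mat_{2^n}$, then
$\nu(B_1,B_2)\in2^{-n}\Z$. By \eqref{maximal} and Lemma \ref{rational}, the
ranks of all elements of $\cN_n$ lie in $2^{-n}\Z$. Let $e$ be the image under
$\iota_1$ of a diagonal matrix unit of $\Mat_{2^n}$. Then $\cN_n$ is the ring
of $2^n\times2^n$ matrices over $e\cN_ne$. A non-zero $z\in e\cN_ne$ must have
rank $2^{-n}=\rk(e)$. So $z+1-e$ has rank $1$. It is invertible in $\cM_K$,
hence in $\cN_n$. Thus $e\cN_ne$ is a skew field.

It follows that $\cN_\infty$ is regular and has a unique pseudo-rank function.
Its completion $\cN$ is therefore simple, regular and self-injective on both
sides. It is not Artinian, since it contains $\Mat_{2^n}$ for every $n$.
\end{proof}

\subsection{The derivation}
Let $\cT$ be the rank completion of
$\cA\otimes\cA=\varinjlim\Mat_{2^n}\otimes\Mat_{2^n}$. The maps
$a\mapsto a\otimes1$ and $b\mapsto1\otimes b$ extend to rank preserving
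homomorphisms $\lambda,\lambda':\cM_K\to\cT$ with commuting images. By
continuity,
\begin{equation}\label{product}
\rk(\lambda(a)\lambda'(b))=\rk(a)\rk(b).
\end{equation}
Let $\Omega=\cM_K\otimes\cM_K$ be the algebraic tensor product. It is a simple
algebra, because $\cM_K$ is simple with centre $K$. So
$a\otimes b\mapsto\lambda(a)\lambda'(b)$ embeds $\Omega$ in $\cT$. We regard
$\Omega$ as an $\cM_K$-bimodule by
$a\cdot(a'\otimes b')\cdot b=aa'\otimes b'b$. Inside $\cT$ this action is
$a\cdot\xi\cdot b=\lambda(a)\xi\lambda'(b)$.

\begin{lemma}\label{derivation}
There is a derivation $\partial:\cN_\infty\to\Omega$ such that $\partial z=0$
for $z\in\iota_1(\cA)$ and $\partial z=z\otimes1-1\otimes z$ for
$z\in\iota_2(\cA)$.
\end{lemma}

\begin{proof}
Let $\cS\subseteq\Mat_{2\times2}(\cT)$ be the algebra of the matrices
$$\langle z,\xi\rangle=\begin{pmatrix}\lambda(z)&\xi\\0&\lambda'(z)
\end{pmatrix},\qquad z\in\cM_K,\ \xi\in\Omega.$$
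Its multiplication is
$\langle z,\xi\rangle\langle z',\xi'\rangle
=\langle zz',z\cdot\xi'+\xi\cdot z'\rangle$. The two homomorphisms
$$a\mapsto\langle\iota_1(a),0\rangle,\qquad
a\mapsto\langle\iota_2(a),\iota_2(a)\otimes1-1\otimes\iota_2(a)\rangle$$
induce a homomorphism $\Theta:\cA*\cA\to\cS$. Let $\rho$ be the Sylvester rank
function that $\Theta$ induces from the normalized rank of
$\Mat_{2\times2}(\cT)$. Since $\Theta(B)$ is block triangular with diagonal
blocks $\lambda(\iota(B))$ and $\lambda'(\iota(B))$, we have
$\rho(B)\geq\rk\iota(B)$. On each copy of $\cA$ the function $\rho$ agrees
with $\rk$ by uniqueness. So Theorem \ref{main} gives the opposite inequality,
and $\rho=\rk\circ\,\iota$.

By Lemma \ref{rational}, the rule
$$\iota(u)\iota(B)^{-1}\iota(v)\mapsto\Theta(u)\Theta(B)^{-1}\Theta(v)$$
defines a homomorphism on $\cN_\infty$. The kernel of the projection
$\cS\to\cM_K$ has square zero, so $\Theta(B)^{-1}$ is a matrix over $\cS$
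whenever $\iota(B)$ is invertible. Hence this homomorphism has the form
$z\mapsto\langle z,\partial z\rangle$, and $\partial$ is the required
derivation.
\end{proof}

\subsection{The inequality}
Transposition extends from $\cA$ to a rank preserving anti-automorphism
$b\mapsto b^\tp$ of $\cM_K$. Define an injective linear map
$\pi:\Omega\to\cT$ by $\pi(a\otimes b)=\lambda(a)\lambda'(b^\tp)$, and put
$\|\xi\|=\rk\pi(\xi)$. Under $\pi$ both actions of $\cM_K$ become
multiplications from the left:
\begin{equation}\label{left}
\pi(a\cdot\xi\cdot b)=\lambda(a)\lambda'(b^\tp)\pi(\xi).
\end{equation}

\begin{lemma}\label{estimate}
Let $j\in\{1,2\}$ and let $\partial_j:\cN_\infty\to\Omega$ be a derivation
that vanishes on $\iota_j(\cA)$. Put $a=\iota_j(J_n)$. Then for every
$z\in\cN_\infty$,
$$\|\partial_jz\|\leq2\rk(az-za)+2^{-n}.$$
\end{lemma}

\begin{proof}
Let $c=az-za$. As $\cN_\infty$ is regular, $c=cc'c$ for some
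$c'\in\cN_\infty$. Then
$\partial_jc=\partial_j(cc')\cdot c+cc'\cdot\partial_jc$, and \eqref{left}
gives $\|\partial_jc\|\leq2\rk(c)$. On the other hand $\partial_ja=0$, so
$$\pi(\partial_jc)=\big(\lambda(a)-\lambda'(a^\tp)\big)\pi(\partial_jz).$$
The first factor on the right is the image of $J_n\otimes1-1\otimes J_n^\tp$
under the homomorphism $\Mat_{2^n}\otimes\Mat_{2^n}\to\cT$ that sends
$f\otimes g$ to $\lambda(\iota_j(f))\lambda'(\iota_j(g^\tp)^\tp)$. The matrix
$J_n\otimes1-1\otimes J_n^\tp$ represents commutation with $J_n$, and the
centralizer of $J_n$ has dimension $2^n$. So this factor has rank $1-2^{-n}$.
Multiplication by it lowers ranks by at most $2^{-n}$, which proves the lemma.
\end{proof}

We apply Lemma \ref{estimate} to $\partial_1=\partial$ and to
$\partial_2z=\partial z-(z\otimes1-1\otimes z)$. Adding the two estimates and
letting $n\to\infty$, we obtain
\begin{equation}\label{poincare}
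\|z\otimes1-1\otimes z\|\leq2\rk(xz-zx)+2\rk(yz-zy)
\end{equation}
for all $z\in\cN_\infty$. Both sides are continuous in $z$, so
\eqref{poincare} holds on $\cN$. If $z$ is central in $\cN$, then
$z\otimes1=1\otimes z$, and hence $z\in K$.

Let $e\in\cN$ be an idempotent. Then $f=\lambda(e)$ and $g=\lambda'(e^\tp)$
are commuting idempotents, and $f-g$ is the difference of the orthogonal
idempotents $f(1-g)$ and $(1-f)g$. By \eqref{product},
$$\|e\otimes1-1\otimes e\|=\rk(f-g)=2\rk(e)(1-\rk(e)).$$
Thus \eqref{poincare} implies \eqref{gap}.

Suppose finally that $\cN\cong\cM_D$ for a skew field $D$. The isomorphism
preserves ranks, since the rank function of a continuous factor is unique.
Choose $x',y'$ in some $\Mat_{2^n\times2^n}(D)$ at distance less than $1/16$
from the images of $x$ and $y$. In
$\Mat_{2^{n+1}\times2^{n+1}}(D)$ they are block diagonal, so they commute with
an idempotent $e$ of rank $1/2$. The right side of \eqref{gap} is then less
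than $1/4$, while the left side equals $1/4$. This contradiction finishes the
proof of Theorem \ref{subfactor}. \qed

\end{document}
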